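\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[a4paper,left=22mm,right=22mm,top=22mm,bottom=25mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\def\<{\langle}
\def\>{\rangle}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Transport noise prevents blow-up in energy-supercritical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-40pt}

\begin{abstract}
We consider defocusing wave equations and systems on the torus $\T^d$ with a smooth transport noise acting on the velocity. The noise is linear and conserves the energy pathwise. We prove that, however small its intensity, smooth data of any size almost surely give rise to global smooth solutions. The nonlinearity may have any polynomial order $p$ if $3\le d\le 6$, and any order $p<\frac{d+2}{d-6}$ if $d\ge 7$. This range is energy-supercritical in every dimension, and it contains equations that are known to blow up without noise. The proof combines an interaction Morawetz estimate created by the noise with weighted energy estimates in two frames, one at rest and one following the stochastic flow.
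\end{abstract}

\section{Introduction}\label{sec-intro}

A wave in a nonlinear medium carries a fixed amount of energy, but the conservation law does not say where this energy goes. If enough of it gathers in a shrinking region, the amplitude becomes infinite in finite time. The standard model for this question is the defocusing equation
\begin{equation}\label{eq-NLW}
\partial_t^2u=\Delta u-|u|^{p-1}u
\end{equation}
in dimension $d\ge3$. When the medium is stirred by a rapidly fluctuating flow, one may hope that the stirring interferes with such a concentration. We shall prove that it does, even if the flow is smooth, arbitrarily weak, and takes no energy out of the wave.

Let us first summarize what is known without noise. The energy controls the nonlinearity when $p\le\frac{d+2}{d-2}$, and global regularity in this range goes back to J\"orgens \cite{Jor61}, Struwe \cite{Str88}, Grillakis \cite{Gri90} and Shatah and Struwe \cite{SS93}. For larger $p$ the equation is called energy-supercritical, and smooth solutions can blow up. Tao \cite{Tao16} constructed blow-up for certain defocusing systems with $d=3$ and any $p>5$. For complex-valued solutions of \eqref{eq-NLW}, blow-up was proved by Shao, Wei and Zhang \cite{SWZ24} for $d\ge4$ and large odd $p$, and by Buckmaster and Chen \cite{BC24} for $(d,p)=(4,7)$. Real-valued examples are very recent. Cadiot, Ionescu and Palasek \cite{CIP26} obtained them for $(d,p)=(6,7),(7,5),(9,3)$ and in all higher dimensions, and Shao, Wei and Zhang \cite{SWZ26} for every $d\ge4$ and all large odd $p$.

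The subject of this paper is the stochastic wave equation
\begin{equation}\label{eq-Strat}
\partial_t^2u=\Delta u-f(u)+\dot W\circ\nabla\partial_tu,\qquad W(t,x)=\sum_k\sigma_k(x)B^k_t,
\end{equation}
on $\T^d=\R^d/\Z^d$. The unknown $u$ takes values in $\R^m$, and $f=\nabla F$ for a potential $F\ge0$. The $\sigma_k$ are divergence-free vector fields, the $B^k$ are independent real Brownian motions, and $\circ$ denotes Stratonovich integration. This model was proposed by Liu and Luo \cite{LL25}. For globally Lipschitz $f$ they constructed weak solutions, and showed that a damping term $\kappa\Delta\partial_tu$ emerges when the correlation length of the noise tends to zero. Such a damping has a strong effect: Kalantarov and Zelik \cite{KZ09} proved that the damped scalar equation in three dimensions is globally well posed for defocusing nonlinearities of any polynomial growth. For a fixed smooth noise, however, there is no damping, and the energy is exactly conserved.

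Regularization by transport noise was discovered for linear transport equations by Flandoli, Gubinelli and Priola \cite{FGP10}. For nonlinear equations, the main route to suppressing blow-up has been the scaling limit of Galeati \cite{Gal20}. It was used by Flandoli and Luo \cite{FL21}, by Flandoli, Galeati and Luo \cite{FGL21}, and recently by Agresti \cite{Agr26} for the three-dimensional Navier--Stokes equations in velocity form. In these results the noise is chosen according to the size of the data, and the conclusion holds with probability close to one. Almost sure results are available for noises with superlinear growth in the solution, see \cite{BFMZ24}. Closer in spirit to the present work is the theorem of Debussche and Tsutsumi \cite{DT11} that white noise dispersion makes the one-dimensional quintic Schr\"odinger equation globally well posed; that equation is critical for the conserved mass.

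We show that for \eqref{eq-Strat} neither a scaling limit nor a large intensity is needed. One fixed noise prevents blow-up, with probability one, for each smooth initial datum. We know of no earlier large-data global regularity theorem for supercritical wave equations with transport noise.

We use the following notation. The distance from $x$ to $0$ in $\T^d$ is $|x|$, the ball of radius $r$ about $x$ is $B_r(x)$, and $*$ is convolution on $\T^d$. The $L^2$ inner product is $\<\cdot,\cdot\>$. For an integer $r\ge0$ we set $\|g\|_{H^r}^2=\sum_{|\alpha|\le r}\|\partial^\alpha g\|_{L^2}^2$ and
$$\cH^r=H^{r+1}\times H^r,\qquad \|(u,v)\|_{\cH^r}^2=\|u\|_{H^r}^2+\|\nabla u\|_{H^r}^2+\|v\|_{H^r}^2 .$$
We abbreviate $L_k=\sigma_k\cdot\nabla$. A filtered probability space carrying the $B^k$ and satisfying the usual conditions is fixed throughout.

\subsection{Global well-posedness}

Our hypotheses on the noise and on the potential are as follows.

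\begin{assumption}\label{asp}
Let $d\ge3$, $m\ge1$, $p\ge1$, and let $s>\frac d2+2$ be an integer.

(A1) The vector fields $\sigma_k$ are smooth and divergence-free, $\sum_k\|\sigma_k\|_{C^n}^2<\infty$ for every $n$, and for some $\kappa>0$,
\begin{equation}\label{eq-cov}
\sum_k\sigma_k(x)\otimes\sigma_k(x)=2\kappa I_d,\qquad x\in\T^d .
\end{equation}

(A2) The potential $F\in C^{s+2}(\R^m)$ is nonnegative, its derivatives of order at most $s+1$ grow at most polynomially, and $f=\nabla F$ satisfies
\begin{equation}\label{eq-growth}
|f(y)|\le C\big(1+F(y)\big)^{\frac p{p+1}},\qquad y\in\R^m .
\end{equation}
\end{assumption}

No convexity of $F$ is required. Condition (A2) holds for $F(y)=\frac1{p+1}|y|^{p+1}$ if $p$ is an odd integer or $p>s+1$. In particular, for $d=3$ and $s=4$ it holds for every real $p>5$. After adding a constant, it also holds for any smooth potential that is positive and homogeneous of degree $p+1$ outside a ball, which is the class considered in \cite{Tao16}.

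By (A1) we have $\sum_kL_k^2=2\kappa\Delta$. With $v=\partial_tu$, the It\^o form of \eqref{eq-Strat} is therefore
\begin{equation}\label{eq-SWE}\tag{SWE}
\left\{\begin{aligned}
&du=v\,dt,\\
&dv=\big(\Delta u-f(u)+\kappa\Delta v\big)\,dt+\sum_kL_kv\,dB^k_t,\\
&(u(0),v(0))=(u_0,v_0).
\end{aligned}\right.
\end{equation}
By a solution we mean an adapted process with continuous paths in $\cH^s$ that satisfies \eqref{eq-SWE} in integral form, the second equation being an identity in $H^{s-2}$. Here is the main result.

\begin{theorem}\label{thm-main}
Let Assumption \ref{asp} hold, and suppose that
\begin{equation}\label{eq-range}
3\le d\le6,\qquad\text{or}\qquad d\ge7\ \text{ and }\ p<\frac{d+2}{d-6}.
\end{equation}
Then for every $(u_0,v_0)\in\cH^s$, equation \eqref{eq-SWE} has a pathwise unique solution defined for all $t\ge0$. Almost surely, the energy
$$\int_{\T^d}\Big(\frac12|v|^2+\frac12|\nabla u|^2+F(u)\Big)\,dx$$
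is constant in time. There is $c>0$ such that, for every $T>0$,
\begin{equation}\label{eq-tail}
\P\Big(\sup_{t\le T}\|(u(t),v(t))\|_{\cH^s}\ge R\Big)\le CR^{-c},\qquad R\ge1,
\end{equation}
where $C$ depends on the data only through an upper bound for their norm in $\cH^s$.

If (A2) holds for every $s$ and the data are smooth, then almost surely $u,v\in C([0,\infty);C^\infty(\T^d))$.
\end{theorem}

The simplest admissible noise is $W=\sqrt{2\kappa}\,B$, where $B$ is a standard Brownian motion in $\R^d$. Thus, for every $\kappa>0$ and every odd $p$, smooth solutions of
$$\partial_t^2u=\Delta u-u^p+\sqrt{2\kappa}\,\dot B\circ\nabla\partial_tu$$
on $\T^3,\dots,\T^6$ are almost surely global.

\begin{remark}\label{rmk-blowup}
The theorem is false without noise. The range \eqref{eq-range} contains the systems of \cite{Tao16}, the examples of \cite{SWZ24,SWZ26} in dimensions $4$, $5$ and $6$, the example of \cite{BC24}, and the three cases $(d,p)=(6,7),(7,5),(9,3)$ of \cite{CIP26}. These blow-up solutions are constructed on $\R^d$. By finite speed of propagation they can be placed on a large torus, and rescaling that torus to $\T^d$ only multiplies $F$ by a constant. In each of these cases there are smooth data whose solution blows up when $W=0$, and is almost surely global for every noise satisfying (A1).
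\end{remark}

\subsection{Non-concentration of the energy}

We split the energy density into a kinetic part and a potential part, adding $1$ to the latter for convenience:
\begin{equation}\label{eq-densities}
K=\frac12|v|^2,\qquad U=1+\frac12|\nabla u|^2+F(u),\qquad e=K+U .
\end{equation}
Under Assumption \ref{asp} alone, \eqref{eq-SWE} has a unique maximal solution on a random interval $[0,\tau_*)$, see Lemma \ref{lem-local}. Our second result is an a priori estimate for this solution which does not require \eqref{eq-range}.

\begin{theorem}\label{thm-interaction}
Let Assumption \ref{asp} hold, let $(u_0,v_0)\in\cH^s$ and $\gamma\in(0,d-2)$, and put
$$I_t=\iint\frac{e(t,x)\,e(t,y)}{|x-y|^\gamma}\,dx\,dy,\qquad t<\tau_* .$$
For every $T>0$ there is a constant $C$ such that, for all $\lambda>0$,
$$\P\Big(\sup_{t<T\wedge\tau_*}I_t\ge\lambda\Big)\le\frac C\lambda,\qquad
\E\int_0^{T\wedge\tau_*}\!\!\iint\frac{K(t,x)\,U(t,y)}{|x-y|^{\gamma+2}}\,dx\,dy\,dt\le C .$$
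\end{theorem}

Restricting both variables in $I_t$ to one ball gives
\begin{equation}\label{eq-ball}
\int_{B_r(x)}e(t,y)\,dy\le(2r)^{\gamma/2}I_t^{1/2}.
\end{equation}
So, almost surely, the energy in a ball of radius $r$ decays like any power of $r$ below $\frac{d-2}2$, uniformly in the centre and in $t<T\wedge\tau_*$.

The next remark describes the mechanism behind both theorems.

\begin{remark}\label{rmk-idea}
The noise carries $K$ along Brownian trajectories and leaves $U$ in place. For an observer at rest, the mean energy balance therefore contains the term $\kappa\Delta K$. For an observer following the flow, it contains $\kappa\Delta U$ instead. Both terms have a good sign when tested against the superharmonic weight $|x|^{-\gamma}$, $\gamma<d-2$. If the same weight is applied to a pair of points, the mixed product $K(x)U(y)$ is dissipated, and this gives Theorem \ref{thm-interaction}.

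Now take $\gamma$ close to $d-2$. Let $V$ be the supremum of $|v|$ and $\Lambda$ the supremum of $|x|^{-\gamma}*e$. The estimate at rest bounds $\Lambda$ by its kinetic part, and together with \eqref{eq-ball} it gives $\Lambda\lesssim V^\theta$. The estimate along the flow bounds the time integral of the force on each characteristic, and gives $V\lesssim\Lambda^\beta$. Here
\begin{equation}\label{eq-exponents}
\theta=\frac{2(d-2)}{d+2},\qquad\beta=\frac p{p+1},
\end{equation}
and both bounds hold in the sense of moments, up to a small power of a high Sobolev norm. Condition \eqref{eq-range} says exactly that $\theta\beta<1$, so the two bounds close.

Several ingredients have well-known ancestors. Singular weights in local conservation laws go back to Morawetz \cite{Mor68}, and their two-point version to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT04}; in those works the good sign comes from the momentum balance. A two-point computation with a Green kernel under transport noise is central to the work of Coghi and Maurelli \cite{CM23} on the Euler equations. The way we remove $\Delta u$ in Lemma \ref{lem-velocity} is a form of the It\^o--Tanaka trick of \cite{FGP10}.
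\end{remark}

\subsection{Organization of the paper}

Section \ref{sec-prelim} contains examples of noise, the local theory, and the weights and stochastic tools that we need. Theorem \ref{thm-interaction} is proved in Section \ref{sec-interaction}. The estimates in the two frames are derived in Section \ref{sec-frames}, and Section \ref{sec-proof} combines them to prove Theorem \ref{thm-main}.

\section{Preliminaries}\label{sec-prelim}

From now on, $C$ may depend on the objects in Assumption \ref{asp}, on $T$, on $\gamma$, on the Sobolev and moment exponents in use, and on an upper bound for $\|(u_0,v_0)\|_{\cH^s}$. It does not depend on the parameters $\eps$, $R$ and $\lambda$, except where indicated by a subscript.

\begin{example}\label{ex-noise}
The $d$ constant fields obtained by multiplying the standard basis of $\R^d$ by $\sqrt{2\kappa}$ satisfy (A1). This noise cannot be removed by translating the coordinates, because it acts on $v$ and not on $u$.

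For a space-dependent example, take a real form of \cite[Example 2.1]{LL25}. For each $j\in\Z^d\setminus\{0\}$ let $a_{j,1},\dots,a_{j,d-1}$ be an orthonormal basis of $j^\perp$, and consider the fields
$$c_j\,a_{j,i}\cos(2\pi j\cdot x),\qquad c_j\,a_{j,i}\sin(2\pi j\cdot x).$$
Suppose the $c_j$ depend only on $|j|$, decay faster than any power, and are not all zero. The symmetries of the lattice give $\sum_jc_j^2\big(I_d-\frac{j\otimes j}{|j|^2}\big)=\frac{d-1}d\sum_jc_j^2\,I_d$, so (A1) holds.
\end{example}

The local theory is standard, and rests on the commutator estimate for degenerate parabolic equations found, for instance, in \cite{RL18}. We include the argument because we need its quantitative form.

\begin{lemma}\label{lem-linear}
Let $r\ge2$ be an integer, let $(u_0,v_0)\in\cH^r$, and let $g$ be progressively measurable with $\E\int_0^T\|g\|_{H^r}^2dt<\infty$. Then \eqref{eq-SWE} with $-f(u)$ replaced by $g$ has a unique adapted solution with paths in $C([0,T];\cH^r)$. For every stopping time $\tau\le T$,
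\begin{equation}\label{eq-linear}
\E\sup_{t\le\tau}\|(u,v)\|_{\cH^r}^2\le C\Big(\|(u_0,v_0)\|_{\cH^r}^2+\E\int_0^\tau\|g\|_{H^r}^2\,dt\Big),
\end{equation}
with $C$ independent of the data and of $g$.
\end{lemma}

\begin{proof}
For the a priori estimate we allow any integer $r\ge0$. Let $w\in H^{r+2}$ and $|\alpha|\le r$, and put $T_k=[\partial^\alpha,L_k]$. Since $L_k$ is skew-adjoint and $\partial^\alpha L_k^2=L_k\partial^\alpha L_k+L_kT_k+[T_k,L_k]$, we have
$$\<\partial^\alpha w,\partial^\alpha L_k^2w\>+\|\partial^\alpha L_kw\|_{L^2}^2=\|T_kw\|_{L^2}^2+\<\partial^\alpha w,[T_k,L_k]w\>,\qquad
\<\partial^\alpha w,\partial^\alpha L_kw\>=\<\partial^\alpha w,T_kw\>.$$
Both $T_k$ and $[T_k,L_k]$ are differential operators of order at most $r$. Summing over $k$ and $\alpha$, we find
$$2\kappa\<w,\Delta w\>_{H^r}+\sum_k\|L_kw\|_{H^r}^2\le C\|w\|_{H^r}^2,\qquad\sum_k\<w,L_kw\>_{H^r}^2\le C\|w\|_{H^r}^4 .$$
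For a solution with continuous paths in $\cH^{r+2}$, It\^o's formula for $\cN=\|(u,v)\|_{\cH^r}^2$ now gives
$$d\cN\le\big(C\cN+\|g\|_{H^r}^2\big)dt+dM,\qquad d[M]\le C\cN^2dt,$$
where $M$ is a local martingale. Localization, the Burkholder--Davis--Gundy inequality and Gr\"onwall's lemma yield \eqref{eq-linear}. The case $r=0$ proves uniqueness.

The same estimate holds for the Fourier--Galerkin approximations, because the projections are orthogonal in every $H^r$. If $u_0,v_0,g$ have finitely many Fourier modes, these approximations are bounded in $L^2(\Omega\times[0,T];\cH^n)$ for every $n$. A weak limit solves the linear system, and by the equation it has a version with continuous paths in every $\cH^n$. In general we truncate the Fourier series of $u_0,v_0,g$. By linearity and \eqref{eq-linear}, the corresponding solutions converge in $L^2(\Omega;C([0,T];\cH^r))$, and the limit is the required solution.
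\end{proof}

By Moser's composition estimate \cite[Chapter 13, \S3]{Tay11} and (A2), there is $a\ge0$, depending only on $F$ and $s$, such that
\begin{equation}\label{eq-Moser}
\|f(u)\|_{H^s}\le C\big(1+\|u\|_{L^\infty}\big)^a\big(1+\|u\|_{H^s}\big).
\end{equation}
Since $Df\in C^s$ and $H^s$ is an algebra, the map $u\mapsto f(u)$ is also Lipschitz on bounded subsets of $H^s$.

\begin{lemma}\label{lem-local}
Under Assumption \ref{asp}, for each $(u_0,v_0)\in\cH^s$ there are a stopping time $\tau_*>0$ and a pathwise unique solution of \eqref{eq-SWE} on $[0,\tau_*)$ with the following property. The stopping times
$$\tau_R=\inf\big\{t\in[0,\tau_*):\|(u(t),v(t))\|_{\cH^s}\ge R\big\},\qquad\inf\emptyset=\infty,$$
increase to $\tau_*$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth compactly supported function equal to $1$ on $[0,1]$. The map $u\mapsto\chi(\|u\|_{H^s}/R)f(u)$ is globally Lipschitz on $H^s$. By Lemma \ref{lem-linear} and Picard iteration, the equation with this truncated nonlinearity has a global solution, which solves \eqref{eq-SWE} until its norm reaches $R$. As long as two solutions of \eqref{eq-SWE} have norm at most $R$, they satisfy $\|f(u)-f(u')\|_{L^2}\le C_R\|u-u'\|_{L^2}$. The a priori estimate with $r=0$ and Gr\"onwall's lemma then show that they coincide. Hence the truncated solutions are consistent, and we let $R\to\infty$.
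\end{proof}

We turn to the weights. For $\gamma\in(0,d-2)$ and $\eps\in(0,\frac14]$, define smooth even functions on $\T^d$ by
$$\rho(x)=\Big(\eps^2+\frac1{\pi^2}\sum_{i=1}^d\sin^2(\pi x_i)\Big)^{1/2},\qquad\varphi=\rho^{-\gamma},\qquad\psi=\rho^{-\gamma-2}.$$
Note that $\frac2\pi|x|\le\rho(x)\le\eps+|x|$. In particular, $\|\varphi\|_{L^1}\le C$. We also set
$$\delta=d-2-\gamma,\qquad c_0=\frac{\kappa\gamma\delta}3,\qquad
\Gamma(x,y)=2\kappa\Delta\varphi(x-y)-\sum_k\sigma_k(x)\otimes\sigma_k(y):\nabla^2\varphi(x-y).$$

\begin{lemma}\label{lem-weight}
Uniformly in $\eps$, we have
\begin{equation}\label{eq-superharmonic}
\kappa\Delta\varphi\le-3c_0\psi+C\varphi,\qquad|\nabla\varphi|\le\gamma\sqrt{\varphi\psi},
\end{equation}
and
\begin{equation}\label{eq-Gamma}
|\Gamma(x,y)|+\Big(\sum_k\big|(\sigma_k(x)-\sigma_k(y))\cdot\nabla\varphi(x-y)\big|^2\Big)^{1/2}\le C\varphi(x-y).
\end{equation}
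Moreover, for every Lipschitz function $g$ and every $n\ge1$,
\begin{equation}\label{eq-average}
\|g\|_{L^\infty}\le C\eps^{-d/n}\|g\|_{L^n}+\eps\|\nabla g\|_{L^\infty},\qquad
|g(x)|\le C\eps^{-\delta}(\psi*|g|)(x)+\eps\|\nabla g\|_{L^\infty}.
\end{equation}
\end{lemma}

\begin{proof}
The function $h=\rho^2$ satisfies $\partial_ih=\pi^{-1}\sin(2\pi x_i)$ and $\partial_i^2h=2-4\sin^2(\pi x_i)$. Hence $|\nabla h|^2\le4h$ and $\Delta h\ge2d-4\pi^2h$. It follows that $|\nabla\varphi|\le\gamma\rho^{-\gamma-1}$, that $|\nabla^2\varphi|\le C\psi$, and that
$$\Delta\varphi=-\frac\gamma2h^{-\frac\gamma2-1}\Delta h+\frac{\gamma(\gamma+2)}4h^{-\frac\gamma2-2}|\nabla h|^2\le-\gamma(d-2-\gamma)\psi+2\pi^2\gamma\varphi .$$
This proves \eqref{eq-superharmonic}. By \eqref{eq-cov} and the symmetry of $\nabla^2\varphi$,
$$\Gamma(x,y)=\frac12\sum_k\big(\sigma_k(x)-\sigma_k(y)\big)^{\otimes2}:\nabla^2\varphi(x-y).$$
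Since $\sum_k|\sigma_k(x)-\sigma_k(y)|^2\le C\rho(x-y)^2$, we obtain \eqref{eq-Gamma}.

Finally, $|g(x)|$ is at most $\eps\|\nabla g\|_{L^\infty}$ plus the average of $|g|$ over $B_\eps(x)$. This average is bounded by $C\eps^{-d/n}\|g\|_{L^n}$. It is also bounded by $C\eps^{-\delta}(\psi*|g|)(x)$, because $\psi\ge(2\eps)^{\delta-d}$ on $B_\eps(0)$.
\end{proof}

The following lemma gives moment bounds when the quadratic variation of a martingale is controlled by a dissipation term.

\begin{lemma}\label{lem-martingale}
Let $q\ge2$ and let $\tau\le T$ be a stopping time. Let $Y\ge0$ be a continuous semimartingale, $D\ge0$ a bounded progressively measurable process, $M$ a continuous local martingale, and $H\ge0$ a random variable. Suppose that on $[0,\tau]$, for a constant $C_0\ge0$,
$$dY\le(C_0Y-D)\,dt+dM,\qquad d[M]\le H(D+H)\,dt .$$
Then, with $C$ depending only on $q$, $C_0$ and $T$,
$$\E\Big(\sup_{t\le\tau}Y_t+\int_0^\tau D_t\,dt\Big)^q\le C\,\E\big(Y_0^q+H^q\big).$$
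\end{lemma}

\begin{proof}
Put $A=\int_0^\tau D_t\,dt$ and $\widetilde M_t=\int_0^t\exp(-C_0r)\,dM_r$. For $t\le\tau$,
$$\exp(-C_0t)\,Y_t+\int_0^t\exp(-C_0r)D_r\,dr\le Y_0+\widetilde M_t ,$$
and $[\widetilde M]_\tau\le HA+TH^2$. The Burkholder--Davis--Gundy and Young inequalities give
$$\E\Big(\sup_{t\le\tau}Y_t+A\Big)^q\le C\,\E Y_0^q+C\,\E\big(HA+H^2\big)^{q/2}\le C\,\E\big(Y_0^q+H^q\big)+\frac12\E A^q .$$
The last term is finite, so it can be absorbed.
\end{proof}

Lastly, we recall two facts about the characteristics
$$dX_t(x)=-\sum_k\sigma_k(X_t(x))\circ dB^k_t,\qquad X_0(x)=x .$$
The It\^o and Stratonovich forms agree, since $\sum_k\sigma_k\cdot\nabla\sigma_k=\dv\sum_k\sigma_k\otimes\sigma_k=0$. First, $X$ has a version continuous in $(t,x)$ such that, almost surely, every $X_t$ is a diffeomorphism of $\T^d$ preserving Lebesgue measure \cite[Chapter 4]{Kun90}. Second, suppose that a random field satisfies $dh=h'\,dt+\sum_kh_k\,dB^k$, where $h$, $h'$ and $(h_k)_k$ are adapted and continuous in time with values in $C^2$, $C^0$ and $C^1(\T^d;\ell^2)$ respectively. For each $x$, the It\^o--Wentzell formula \cite{Kry11} then reads
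\begin{equation}\label{eq-IW}
d\big[h(t,X_t)\big]=\Big(h'+\kappa\Delta h-\sum_kL_kh_k\Big)(t,X_t)\,dt+\sum_k(h_k-L_kh)(t,X_t)\,dB^k_t .
\end{equation}
Since $s>\frac d2+2$, it applies to $u$ and $v$ up to each time $\tau_R$.

\section{Non-concentration of the energy}\label{sec-interaction}

In this section $(u,v)$ is the maximal solution, and all identities hold on $[0,\tau_*)$. We begin with the local energy balance, in which the noise acts only on the kinetic density.

\begin{lemma}\label{lem-balance}
With $J=\sum_{i=1}^mv^i\nabla u^i$, we have
\begin{equation}\label{eq-balance}
de=\big(\dv J+\kappa\Delta K\big)\,dt+\sum_k\dv(\sigma_kK)\,dB^k_t .
\end{equation}
In particular, the energy is conserved. Furthermore, for all $x,z\in\T^d$,
\begin{align}
|\nabla\varphi(z)|\,|J(x)|&\le c_0\,\psi(z)K(x)+C\varphi(z)U(x),\label{eq-flux1}\\
|\nabla\varphi(z)|\,|J(x)|&\le c_0\,\psi(z)U(x)+C\varphi(z)K(x).\label{eq-flux2}
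\end{align}
\end{lemma}

\begin{proof}
As $H^{s-2}\subset C^0$, equation \eqref{eq-SWE} holds at each point. By \eqref{eq-cov}, $\frac12\sum_k|L_kv|^2=\kappa|\nabla v|^2$, and we also have $v\cdot\Delta v+|\nabla v|^2=\Delta K$. It\^o's formula therefore gives
$$dK=\big(v\cdot\Delta u-v\cdot f(u)+\kappa\Delta K\big)dt+\sum_kL_kK\,dB^k_t,\qquad dU=\big(\nabla u:\nabla v+v\cdot f(u)\big)dt .$$
Adding these proves \eqref{eq-balance}. Since $|J|\le2\sqrt{KU}$, the left-hand side of \eqref{eq-flux1} and \eqref{eq-flux2} is at most $2\gamma\big(\varphi(z)\psi(z)K(x)U(x)\big)^{1/2}$, by \eqref{eq-superharmonic}. Both bounds follow from Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-interaction}]
We apply It\^o's formula in $L^2$ to the quadratic functional $I^\eps=\<e,\varphi*e\>$. By \eqref{eq-balance}, there is a local martingale $M$ such that
$$dI^\eps=2\<\varphi*e,\dv J+\kappa\Delta K\>\,dt+\sum_k\big\<\dv(\sigma_kK),\varphi*\dv(\sigma_kK)\big\>\,dt+dM .$$
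After integration by parts, the sum over $k$ becomes
$$-\sum_k\iint\sigma_k(x)\otimes\sigma_k(y):\nabla^2\varphi(x-y)\,K(x)K(y)\,dx\,dy ,$$
and the term containing $\Delta K$ becomes $2\kappa\iint\Delta\varphi(x-y)K(x)\big(K(y)+U(y)\big)\,dx\,dy$. The two contributions that are quadratic in $K$ combine into $\Gamma$. Thus $dI^\eps=(S_1+S_2+S_3)\,dt+dM$, where
\begin{align*}
S_1&=\iint\Gamma(x,y)K(x)K(y)\,dx\,dy,\\
S_2&=2\kappa\iint\Delta\varphi(x-y)K(x)U(y)\,dx\,dy,\\
S_3&=-2\iint\nabla\varphi(x-y)\cdot J(x)\,\big(U(y)+K(y)\big)\,dx\,dy .
\end{align*}
Write $G^\eps=\iint\psi(x-y)K(x)U(y)\,dx\,dy$. Lemma \ref{lem-weight} gives $S_1\le CI^\eps$ and $S_2\le-6c_0G^\eps+CI^\eps$. In $S_3$ we use \eqref{eq-flux1} for the part containing $U(y)$ and \eqref{eq-flux2} for the part containing $K(y)$. Since $\psi$ is even, this gives $S_3\le4c_0G^\eps+CI^\eps$. Altogether, with $C_0$ independent of $\eps$,
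$$dI^\eps\le\big(C_0I^\eps-2c_0G^\eps\big)\,dt+dM .$$

It follows that the nonnegative process
$$\exp(-C_0t)\,I^\eps_t+2c_0\int_0^t\exp(-C_0r)\,G^\eps_r\,dr,$$
stopped at $T\wedge\tau_R$, is a supermartingale. Its initial value is at most $\|\varphi\|_{L^1}\|e(0)\|_{L^\infty}^2\le C$. The maximal inequality for nonnegative supermartingales yields
$$\P\Big(\sup_{t\le T\wedge\tau_R}I_t^\eps>\lambda\Big)\le\frac C\lambda,\qquad\E\int_0^{T\wedge\tau_R}G_t^\eps\,dt\le C .$$
We let $R\uparrow\infty$ and $\eps\downarrow0$ by monotone convergence. Since $\lim_{\eps\to0}\rho(x)\le|x|$, the theorem follows.
\end{proof}

\section{Weighted estimates in two frames}\label{sec-frames}

We now fix $T>0$ and a moment exponent $q\ge2$, to be chosen in Section \ref{sec-proof}, and take
$$\gamma=d-2-\frac1q,\qquad\text{so that}\qquad\delta=\frac1q .$$
Let $I_t$ be the functional of Theorem \ref{thm-interaction} for this $\gamma$; it is continuous on $[0,\tau_*)$. Given $R>2+\|(u_0,v_0)\|_{\cH^s}$ and $\lambda>1+I_0$, we set
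\begin{equation}\label{eq-tau}
\eps=R^{-p-1},\qquad\tau=T\wedge\tau_R\wedge\inf\{t<\tau_*:I_t\ge\lambda\}.
\end{equation}
The weights $\varphi$ and $\psi$ are taken with this $\eps$.

The choice of $\eps$ makes the solution regular at scale $\eps$. Indeed, \eqref{eq-growth} says that $(1+F)^{1/(p+1)}$ is Lipschitz, and hence $|f(y)|\le C(1+|y|)^p$. For $t\le\tau$ we have $\|u\|_{C^2}+\|v\|_{C^1}\le CR$, and so
\begin{equation}\label{eq-Lip}
\|\nabla v\|_{L^\infty}+\|\nabla K\|_{L^\infty}+\|\nabla U\|_{L^\infty}\le C\eps^{-1}.
\end{equation}
The two quantities to be compared are
$$V=1+\sup_{t\le\tau}\|v(t)\|_{L^\infty},\qquad\Lambda=1+\sup_{t\le\tau}\|\Theta(t)\|_{L^\infty},\qquad\text{where }\Theta=\varphi*e .$$
Both are bounded random variables, with bounds depending on $R$. Convolving \eqref{eq-balance} with $\varphi$ gives
\begin{equation}\label{eq-Theta}
d\Theta=\big(\nabla\varphi*J+\kappa\,\Delta\varphi*K\big)\,dt+\sum_k\Theta_k\,dB^k_t,\qquad
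\Theta_k(x)=\int\nabla\varphi(x-y)\cdot\sigma_k(y)K(y)\,dy ,
\end{equation}
where $\nabla\varphi*J=\sum_i\partial_i\varphi*J_i$. The exponents $\theta$ and $\beta$ are those of \eqref{eq-exponents}.

\subsection{The frame at rest}

The first step is to interpolate the kinetic part of $\Theta$ between $V$ and the non-concentration estimate.

\begin{lemma}\label{lem-kinetic}
For $t\le\tau$ we have $\|\varphi*K(t)\|_{L^\infty}\le C\lambda^{1/2}V^\theta$.
\end{lemma}

\begin{proof}
Let $r\in(0,1]$ and recall that $\varphi(z)\le C|z|^{-\gamma}$. On $B_r(x)$ we use $K\le V^2$. On the annuli $B_{2^{j+1}r}(x)\setminus B_{2^jr}(x)$ we use \eqref{eq-ball} and $I_t\le\lambda$. This gives
$$\varphi*K(t,x)\le CV^2r^{d-\gamma}+C\sum_{j\ge0}(2^jr)^{-\gamma}(2^jr)^{\gamma/2}\lambda^{1/2}\le C\lambda^{1/2}\big(V^2r^{d-\gamma}+r^{-\gamma/2}\big).$$
For $r=V^{-4/(2d-\gamma)}$, both terms in the last bracket equal $V^{2\gamma/(2d-\gamma)}$. This is at most $V^\theta$, since $\gamma<d-2$ and $V\ge1$.
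\end{proof}

Next we show that the kinetic part controls all of $\Theta$.

\begin{lemma}\label{lem-rest}
We have $\E\Lambda^q\le C\eps^{-d}\lambda^{q/2}\,\E V^{\theta q}$.
\end{lemma}

\begin{proof}
Fix $x\in\T^d$ and put $Y_t=\Theta(t,x)$ and $D_t=c_0\,\psi*K(t,x)$. By \eqref{eq-Theta}, \eqref{eq-superharmonic} and \eqref{eq-flux1},
$$dY\le(CY-D)\,dt+dM,\qquad dM=\sum_k\Theta_k(t,x)\,dB^k_t .$$
Minkowski's inequality in $\ell^2$, \eqref{eq-cov}, \eqref{eq-superharmonic} and the Cauchy--Schwarz inequality give
$$\sum_k\Theta_k^2\le2\kappa\big(|\nabla\varphi|*K\big)^2\le2\kappa\gamma^2(\varphi*K)(\psi*K).$$
By Lemma \ref{lem-kinetic}, we therefore have $d[M]\le HD\,dt$ on $[0,\tau]$ with $H=C\lambda^{1/2}V^\theta$. Since $Y_0\le C$, Lemma \ref{lem-martingale} yields
$$\E\sup_{t\le\tau}\Theta(t,x)^q\le C\lambda^{q/2}\,\E V^{\theta q},$$
uniformly in $x$.

To bring the supremum over $x$ inside the expectation, note that $\|\nabla\Theta\|_{L^\infty}\le\|\varphi\|_{L^1}\|\nabla e\|_{L^\infty}\le C\eps^{-1}$ by \eqref{eq-Lip}. The first inequality in \eqref{eq-average} then gives
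$$\Lambda^q\le C+C\eps^{-d}\int\sup_{t\le\tau}\Theta(t,x)^q\,dx ,$$
and we take expectations.
\end{proof}

\subsection{The frame following the flow}

Along the characteristics the roles of $K$ and $U$ are exchanged. This lets us bound the potential energy that a characteristic meets on its way, namely
$$A(x)=\int_0^\tau U(t,X_t(x))\,dt .$$

\begin{lemma}\label{lem-moving}
For every $x\in\T^d$ we have $\E A(x)^q\le C\eps^{-1}\,\E\Lambda^q$.
\end{lemma}

\begin{proof}
Write $X_t=X_t(x)$ and $Y_t=\Theta(t,X_t)$. We apply \eqref{eq-IW} to \eqref{eq-Theta}, using
$$\Delta\Theta=\Delta\varphi*K+\Delta\varphi*U,\qquad
L_k\Theta_k(z)=\int\sigma_k(z)\otimes\sigma_k(y):\nabla^2\varphi(z-y)K(y)\,dy .$$
The terms with two derivatives of $\varphi$ against $K$ again combine into $\Gamma$, and we obtain
$$dY=\Big(\nabla\varphi*J(X_t)+\kappa\,\Delta\varphi*U(X_t)+\int\Gamma(X_t,y)K(y)\,dy\Big)dt+dM,\qquad dM=\sum_k\eta_k\,dB^k_t,$$
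where
$$\eta_k=\int\nabla\varphi(X_t-y)\cdot\Big[\big(\sigma_k(y)-\sigma_k(X_t)\big)K(y)-\sigma_k(X_t)U(y)\Big]dy .$$
Put $D_t=c_0\,\psi*U(t,X_t)$. By \eqref{eq-superharmonic}, \eqref{eq-Gamma} and \eqref{eq-flux2}, we have $dY\le(CY-D)\,dt+dM$. By Minkowski's inequality, \eqref{eq-Gamma} and \eqref{eq-superharmonic}, with all convolutions evaluated at $X_t$,
$$\sum_k\eta_k^2\le C(\varphi*K)^2+C\big(|\nabla\varphi|*U\big)^2\le C(\varphi*K)^2+C(\varphi*U)(\psi*U)\le C\Lambda(\Lambda+D)$$
on $[0,\tau]$. Since $Y_0\le\Lambda$, Lemma \ref{lem-martingale} with $H=C\Lambda$ gives
$$\E\Big(\int_0^\tau\psi*U(t,X_t)\,dt\Big)^q\le C\,\E\Lambda^q .$$
Finally, the second inequality in \eqref{eq-average} and \eqref{eq-Lip} show that $U\le C\eps^{-\delta}\psi*U+C$ on $[0,\tau]$. The claim follows because $\delta q=1$ and $\Lambda\ge1$.
\end{proof}

We can now integrate the equation for the velocity along the characteristics.

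\begin{lemma}\label{lem-velocity}
With $n=q/\beta$, we have $\E V^n\le C\eps^{-d-1}\,\E\Lambda^q$.
\end{lemma}

\begin{proof}
Applying \eqref{eq-IW} to $v$ and to $u$, and recalling that $\sum_kL_k^2=2\kappa\Delta$, we get
\begin{align*}
d\big[v(t,X_t)\big]&=\big(\Delta u-f(u)\big)(t,X_t)\,dt,\\
d\big[u(t,X_t)\big]&=\big(v+\kappa\Delta u\big)(t,X_t)\,dt-\sum_kL_ku(t,X_t)\,dB^k_t .
\end{align*}
The second identity lets us eliminate $\Delta u$ from the first. For $t\le\tau$, define $Z_t(x)$ by
\begin{equation}\label{eq-Z}
v(t,X_t(x))=v_0(x)+\frac1\kappa\Big(u(t,X_t(x))-u_0(x)-\int_0^tv(r,X_r(x))\,dr\Big)+Z_t(x).
\end{equation}
Then $Z$ is continuous in $(t,x)$, and for each $x$, almost surely,
$$Z_t(x)=\frac1\kappa\sum_k\int_0^tL_ku(r,X_r(x))\,dB^k_r-\int_0^tf\big(u(r,X_r(x))\big)\,dr .$$

Let $Z^*(x)=\sup_{t\le\tau}|Z_t(x)|$. Since $\sum_k|L_ku|^2=2\kappa|\nabla u|^2\le4\kappa U$, the stochastic integral has quadratic variation at most $CA(x)$. By \eqref{eq-growth} and H\"older's inequality,
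$$\int_0^\tau\big|f\big(u(r,X_r(x))\big)\big|\,dr\le C\int_0^\tau U(r,X_r(x))^\beta\,dr\le CA(x)^\beta .$$
We have $n/2\le\beta n=q$. Hence the Burkholder--Davis--Gundy inequality and Lemma \ref{lem-moving} give
\begin{equation}\label{eq-Zbound}
\E Z^*(x)^n\le C\,\E\big(A(x)^{n/2}+A(x)^{\beta n}\big)\le C\eps^{-1}\,\E\Lambda^q .
\end{equation}

Now take the $L^n(\T^d)$ norm in \eqref{eq-Z}. The maps $X_t$ preserve Lebesgue measure, and $u(t)=u_0+\int_0^tv\,dr$. Therefore, for $t\le\tau$,
$$\|v(t)\|_{L^n}\le C+C\int_0^t\|v(r)\|_{L^n}\,dr+\|Z^*\|_{L^n}.$$
Gr\"onwall's lemma gives $\sup_{t\le\tau}\|v(t)\|_{L^n}\le C(1+\|Z^*\|_{L^n})$. By \eqref{eq-average} and \eqref{eq-Lip}, it follows that
$$V^n\le C\eps^{-d}\Big(1+\int Z^*(x)^n\,dx\Big).$$
Taking expectations and using \eqref{eq-Zbound} completes the proof.
\end{proof}

\section{Global well-posedness}\label{sec-proof}

The losses in Lemmas \ref{lem-rest} and \ref{lem-velocity} are powers of $\eps$ that do not depend on $q$. They become negligible once we take roots of high moments, and this allows us to close the argument.

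\begin{proof}[Proof of Theorem \ref{thm-main}]
Local existence, uniqueness and conservation of the energy were obtained in Lemmas \ref{lem-local} and \ref{lem-balance}. It remains to estimate $\P(\tau_R\le T)$. We keep the notation of Section \ref{sec-frames} and proceed in three steps.

\smallskip
\textbf{Step 1: the velocity.} The inequality $\theta\beta<1$ is equivalent to $2(d-2)p<(d+2)(p+1)$, that is, to $(d-6)p<d+2$. It therefore holds under \eqref{eq-range}. Since $\theta q=\theta\beta n$, Lemmas \ref{lem-velocity} and \ref{lem-rest} and Jensen's inequality give
$$\E V^n\le C\eps^{-2d-1}\lambda^{q/2}\,\E V^{\theta\beta n}\le C\eps^{-2d-1}\lambda^{q/2}\big(\E V^n\big)^{\theta\beta}.$$
As $\E V^n$ is finite and $n=q/\beta$, we conclude that
\begin{equation}\label{eq-Vbound}
\big(\E V^n\big)^{1/n}\le C\big(\eps^{-(2d+1)/q}\lambda^{1/2}\big)^{\frac\beta{1-\theta\beta}} .
\end{equation}

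\smallskip
\textbf{Step 2: the Sobolev norm.} Let $\cN^*=\sup_{t\le\tau}\|(u,v)\|_{\cH^s}^2$, which is at most $R^2$. For $t\le\tau$ we have $\|u\|_{L^\infty}\le\|u_0\|_{L^\infty}+TV\le CV$. We combine \eqref{eq-Moser} with the interpolation inequality $\|u\|_{H^s}\le C\|u\|_{L^2}^{1/(s+1)}\|u\|_{H^{s+1}}^{s/(s+1)}$ and with Young's inequality. For every $\nu>0$ and $t\le\tau$, this gives
$$\|f(u)\|_{H^s}^2\le CV^{2a+2}\big(1+(\cN^*)^{\frac s{s+1}}\big)\le\nu\,\cN^*+C_\nu V^b,\qquad b=(2a+2)(s+1).$$
Up to time $\tau$, the pair $(u,v)$ solves the linear system of Lemma \ref{lem-linear} with $g=-f(u)$. We insert the last bound into \eqref{eq-linear} and take $\nu$ small, to obtain
\begin{equation}\label{eq-Nbound}
\E\,\cN^*\le C\,\E V^b .
\end{equation}
The exponent $b$ depends only on $F$ and $s$.

\smallskip
\textbf{Step 3: choice of the parameters.} Set
$$\mu=\frac{b\beta}{1-\theta\beta},\qquad q=\max\big\{2,\ b,\ \mu(p+1)(2d+1)\big\}.$$
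Neither number depends on $R$ or $\lambda$. We have $n\ge b$, and $\eps^{-\mu(2d+1)/q}\le R$ by \eqref{eq-tau}. So \eqref{eq-Vbound} and \eqref{eq-Nbound} yield
$$\E\,\cN^*\le CR\lambda^{\mu/2}.$$
On the event $\{\tau_R\le T\}$, either $\tau<\tau_R$, in which case $I_t$ reaches $\lambda$ before $T\wedge\tau_*$, or $\tau=\tau_R$, in which case $\cN^*=R^2$. By Theorem \ref{thm-interaction} and Markov's inequality,
$$\P(\tau_R\le T)\le\frac C\lambda+\frac{C\lambda^{\mu/2}}R .$$
For large $R$ we may take $\lambda=R^{1/\mu}$, and we find
$$\P(\tau_R\le T)\le CR^{-c},\qquad c=\min\Big\{\frac1\mu,\frac12\Big\}.$$
After enlarging $C$, this holds for all $R\ge1$. Since $\tau_R\le\tau_*$, letting $R\to\infty$ gives $\P(\tau_*\le T)=0$. As $T$ is arbitrary, $\tau_*=\infty$ almost surely, and the last display is \eqref{eq-tail}.

If (A2) holds for every $s$ and the data are smooth, we apply the result for each integer $s>\frac d2+2$. By uniqueness the solutions coincide, which proves the last assertion.
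\end{proof}

We close by indicating where each hypothesis is used and what remains open.

\begin{remark}
For $d=3,4$, Theorem \ref{thm-interaction} can be dispensed with. Using only the conserved energy in Lemma \ref{lem-kinetic} gives the exponent $2(d-2)/d\le1$ in place of $\theta$, which is enough for every $p$. The interaction estimate is what gives all powers in dimensions $5$ and $6$. We do not know whether Theorem \ref{thm-main} holds for $d\ge7$ and $p\ge\frac{d+2}{d-6}$.

Some nondegeneracy of the noise is necessary. If the noise is constant and points only in a direction in which a blow-up solution of the deterministic equation is constant, then that solution also solves \eqref{eq-Strat}. The smoothness of the noise enters through \eqref{eq-Gamma}, the local theory and the stochastic flow. Our constants thus depend on derivatives of the $\sigma_k$, and we make no claim of uniformity along the scaling limit of \cite{LL25}.
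\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{Agr26} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140.

\bibitem{BFMZ24} Z. Brze\'zniak, B. Ferrario, M. Maurelli and M. Zanella, Global well posedness and ergodic results in regular Sobolev spaces for the nonlinear Schr\"odinger equation with multiplicative noise and arbitrary power of the nonlinearity. arXiv:2406.19214.

\bibitem{BC24} T. Buckmaster and J. Chen, Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$. arXiv:2410.15619.

\bibitem{CIP26} M. Cadiot, A. D. Ionescu and S. Palasek, Finite-time blow-up for the real-valued defocusing energy-supercritical NLW. arXiv:2610.06678.

\bibitem{CM23} M. Coghi and M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity. arXiv:2308.03216.

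\bibitem{CKSTT04} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} \textbf{57} (2004), 987--1014.

\bibitem{DT11} A. Debussche and Y. Tsutsumi, 1D quintic nonlinear Schr\"odinger equation with white noise dispersion. \emph{J. Math. Pures Appl.} \textbf{96} (2011), 363--376.

\bibitem{FGL21} F. Flandoli, L. Galeati and D. Luo, Delayed blow-up by transport noise. \emph{Comm. Partial Differential Equations} \textbf{46} (2021), 1757--1788.

\bibitem{FGP10} F. Flandoli, M. Gubinelli and E. Priola, Well-posedness of the transport equation by stochastic perturbation. \emph{Invent. Math.} \textbf{180} (2010), 1--53.

\bibitem{FL21} F. Flandoli and D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} \textbf{180} (2021), 309--363.

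\bibitem{Gal20} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} \textbf{8} (2020), 833--868.

\bibitem{Gri90} M. Grillakis, Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity. \emph{Ann. of Math.} \textbf{132} (1990), 485--509.

\bibitem{Jor61} K. J\"orgens, Das Anfangswertproblem im Gro{\ss}en f\"ur eine Klasse nichtlinearer Wellengleichungen. \emph{Math. Z.} \textbf{77} (1961), 295--308.

\bibitem{KZ09} V. Kalantarov and S. Zelik, Finite-dimensional attractors for the quasi-linear strongly-damped wave equation. \emph{J. Differential Equations} \textbf{247} (2009), 1120--1155.

\bibitem{Kry11} N. V. Krylov, On the It\^o--Wentzell formula for distribution-valued processes and related topics. \emph{Probab. Theory Related Fields} \textbf{150} (2011), 295--319.

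\bibitem{Kun90} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{LL25} C. Liu and D. Luo, Structure preservation and emergent dissipation in stochastic wave equations with transport noise. arXiv:2512.23309.

\bibitem{Mor68} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation. \emph{Proc. Roy. Soc. London Ser. A} \textbf{306} (1968), 291--296.

\bibitem{RL18} B. L. Rozovsky and S. V. Lototsky, \emph{Stochastic Evolution Systems}, 2nd edition. Springer, 2018.

\bibitem{SWZ24} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear wave equation. arXiv:2405.19674.

\bibitem{SWZ26} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear scalar wave equation. arXiv:2610.19757.

\bibitem{SS93} J. Shatah and M. Struwe, Regularity results for nonlinear wave equations. \emph{Ann. of Math.} \textbf{138} (1993), 503--518.

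\bibitem{Str88} M. Struwe, Globally regular solutions to the $u^5$ Klein--Gordon equation. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} \textbf{15} (1988), 495--513.

\bibitem{Tao16} T. Tao, Finite-time blowup for a supercritical defocusing nonlinear wave system. \emph{Anal. PDE} \textbf{9} (2016), 1999--2030.

\bibitem{Tay11} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, 2nd edition. Springer, 2011.

\end{thebibliography}

\end{document}
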